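\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\setlist{topsep=0.5ex,itemsep=0.3ex,leftmargin=*}

\newcommand{\e}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\Gm}{\Gamma}
\newcommand{\Ld}{\Lambda}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\ball}{\mathsf{ball}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\sse}{\subseteq}
\newcommand{\nd}[1]{\langle #1\rangle}
\newcommand{\mlp}{\ensuremath{\mathsf{MLP}}}
\newcommand{\kmlp}{\ensuremath{k\text{-}\mathsf{MLP}}}

\title{Approximation Schemes for Orienteering and Minimum-Latency Problems\\ in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

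\begin{document}
\maketitle

\begin{abstract}
We consider {\em orienteering}, the problem of finding a walk of length at most $B$ that collects maximum reward, in edge-weighted graphs that exclude a fixed minor. We give a randomized {\em polynomial-time approximation scheme} (PTAS) for it. The scheme never exceeds the budget, and it allows arbitrary lengths and rewards. To our knowledge, the best previous polynomial-time guarantee, even for planar graphs, was the factor $2+\e$ that holds in all metrics.

Our main tool is an algorithm that matches the joint reward of any constant number of walks, while adding to their length only an $\e$-fraction of their {\em excess}, the amount by which they are longer than shortest paths. The same algorithm yields PTASs, in every proper minor-closed class, for the weighted {\em minimum-latency problem} with any fixed number of vehicles, and for the minimum-excess path, $\ell$-stroll and $\ell$-MST problems.
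\end{abstract}

\section{Introduction}\label{intro}
Two basic vehicle-routing problems ask which clients to serve, and in what order, when travel time is scarce. In {\em orienteering}, vertices carry rewards, and we seek a walk of length at most $B$ that collects as much reward as possible. In the {\em $k$-minimum-latency problem} (\kmlp), $k$ vehicles must together visit all clients, and we minimize the sum of the visiting times; the case $k=1$ is called \mlp.

In general metrics both problems are APX-hard. The best published approximation factors are $2+\e$ for orienteering~\cite{CKP12}, $3.59$ for \mlp~\cite{CGRT03}, and $7.183$ for \kmlp~\cite{PS15}. Dezfuli, Friggstad, Post and Swamy~\cite{DFPS22} used an algorithm for prize-collecting walks to obtain the factors $3$ for orienteering and $7.183$ for \kmlp{} combinatorially. These algorithms find cheap trees and double them, and their guarantees do not improve when the metric is that of a road network.

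It is natural to ask whether approximation schemes exist in planar graphs, and more generally in graphs that exclude a fixed minor. The classical schemes for planar TSP (e.g.,~\cite{Klein08}) start from a light subgraph that spans the vertices to be visited, and this is not available when choosing those vertices is part of the problem. Orienteering has a further difficulty, namely its hard budget. If the optimal walk is almost a shortest path, then no sacrifice of reward can make up for an error of $\e B$ in length.

\paragraph{Our contributions and related work.}
The {\em excess}~\cite{BCKLMM07} of an $s$-$t$ walk $P$ is $\ex(P)=c(P)-d(s,t)$, where $c(P)$ is its length and $d$ is the shortest-path metric. Fix $h$, $m$ and $\e$, and consider any $m$ walks $P^*_1,\dots,P^*_m$ in a $K_h$-minor-free graph. Our main result (Theorem~\ref{mainthm}) is a randomized polynomial-time algorithm that, given only their end-points, finds walks $P_1,\dots,P_m$ with the same end-points that jointly collect at least as much reward and satisfy
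\[
\sum_{j}c(P_j)\ \le\ \sum_j c(P^*_j)+\e\sum_j\ex(P^*_j).
\]
Here the rewards are polynomially bounded and the lengths are arbitrary. If instead the lengths are polynomially bounded, then the inequality holds for each walk separately. We obtain the following applications (Section~\ref{apps}).

\begin{itemize}
\item {\em Rooted, point-to-point and cycle orienteering have a PTAS in minor-free graphs} (Theorem~\ref{orientthm}). A PTAS was known in Euclidean spaces of fixed dimension~\cite{CH08,GKR22}, and a quasi-polynomial-time scheme (QPTAS) in doubling metrics~\cite{RS24}. We know of no published scheme for planar graphs, even with quasi-polynomial running time. Planar orienteering is strongly NP-hard, since it contains the planar Hamiltonian-path problem, so a fully polynomial scheme is unlikely.

\item {\em Weighted \kmlp{} has a PTAS in minor-free graphs for every fixed $k$}, even with distinct depots (Theorem~\ref{mlpthm}). Sitters~\cite{Sitters21} gave a PTAS for \mlp{} on trees and in the Euclidean plane, and posed the planar case as an open problem.

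\item {\em The minimum-excess path, $\ell$-stroll and $\ell$-MST problems have a PTAS in minor-free graphs} (Theorem~\ref{quotathm}). Cohen-Addad~\cite{CA22} gave a QPTAS for $\ell$-MST (usually called $k$-MST) in these graphs.
\end{itemize}

The closest line of work embeds the graph randomly into a graph of small treewidth, with expected distortion $1+\e$. Polylogarithmic treewidth is achievable for minor-free graphs~\cite{CLPP23,CCCLPP25}, and Le~\cite{Le26} very recently obtained treewidth $O(\log n/\e)$ for planar graphs. Logarithmic treewidth permits polynomial-time dynamic programming, so we claim no priority for the {\em planar} cases of $\ell$-MST, $\ell$-stroll and minimum latency. However, the error of an embedding is proportional to the length of a walk and not to its excess. For orienteering it only gives walks that violate the budget.

Our algorithm builds a polynomial-size family of vertex sets, called regions. It then optimizes over all solutions that can be split recursively along regions so that each part is attached to the rest at $O(1)$ places. These places are not portals fixed in advance, so nothing needs to be paid where the optimum is straight. Three ideas show that a near-optimal solution of this form exists.

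First, we measure a walk at resolution $\tau$ by the least total diameter of sets of diameter at most $\tau$ that cover it. This is a discrete Hausdorff pre-measure. As $\tau$ grows, it decreases from the length of the walk to no less than the distance between its ends, and it drops wherever the walk is crowded. Its decrease pays for all our modifications, over all scales together.

Second, we cut the solution by a random partition and merge nearby crossings. If the solution is short at the current resolution, then few crossings remain. If it is long, then we can afford to reroute a small fraction of the crossings, and the others respect a tree decomposition of a contraction of the graph.

Third, a random partition is bad for a given subproblem with constant probability, and we cannot pay for this at every scale. So we resample until the partition is good. The numbers of trials over $O(\log n)$ consecutive scales sum to $O(\log n)$, and the algorithm can enumerate all such sequences.

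Several ingredients are borrowed. Patching a tour at the boundary of a random cell is due to Arora~\cite{Arora98}. Bartal, Gottlieb and Krauthgamer~\cite{BGK16} distinguish sparse from dense areas, and let a dynamic program choose among several random cuts. Contracting clusters to expose small treewidth appears in~\cite{CLPP23}. Our reduction from orienteering follows~\cite{CH08,GKR22}, and our reduction from \kmlp{} follows~\cite{Sitters21}. We do not improve the factors for general metrics, or handle a number of vehicles that is part of the input. Also, the exponent of our running time is exponential in $\mathrm{poly}(1/\e)$, so the schemes are of theoretical interest only.

\section{Networks, decompositions and random partitions}\label{prelim}
The input is a connected $K_h$-minor-free graph $G_0=(V_0,E_0)$, where $h\ge5$, with positive integer edge lengths. (Edges of length zero can be contracted.) We work in a subdivision $G=(V,E)$ of $G_0$ with integer lengths, specified in Section~\ref{algo}, which is also $K_h$-minor-free. Let $n=|V|$ and $\ball(v,\rho)=\{u\in V:d(u,v)\le\rho\}$. All diameters are measured in the metric $d$ of $G$, and logarithms have base $2$. ``Polynomial'' refers to the bit size of the input, with $h$, $m$ and $\e$ treated as constants.

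\paragraph{Networks.}
A {\em network} $H$ is a finite multigraph, whose vertices we call {\em nodes}. Each node has a {\em position} in $V$ and a {\em color} in $[m]$, and several nodes may have the same position. An edge joins nodes of the same color, and its length is the distance between their positions. We write $H^j$ for the part of color $j$, and $c(\cdot)$ for total length. Some nodes carry a {\em token}; tokens have distinct positions, all in $V_0$. Given rewards $\pi_j:V_0\to\mathbb{Q}_{\ge0}$, a token of color $j$ at position $v$ is worth $\pi_j(v)$, and $\pi(H)$ is the total worth of the tokens.

Given pairs $s_j,t_j\in V_0$, a network is {\em feasible} if each $H^j$ is connected and has two distinct designated nodes, its {\em terminals}, at $s_j$ and $t_j$. In the {\em walk version} we also require these to be its only nodes of odd degree; in the {\em tree version} we do not. A feasible network yields $s_j$-$t_j$ walks (respectively, trees containing $s_j,t_j$) in $G_0$ of length at most $c(H^j)$ that visit the tokens of color $j$. Conversely, such walks or trees yield a feasible network.

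A network $\widehat H$ is a {\em rerouting} of $H$ if:
\begin{enumerate}[(i)]
\item it contains all nodes of $H$, and has the same tokens;
\item every node of $H$ has the same degree parity in both, and every other node has even degree;
\item nodes connected in $H$ are connected in $\widehat H$, and every component of $\widehat H$ contains a node of $H$.
\end{enumerate}
This relation is transitive and preserves feasibility. Replacing a subnetwork of $H$ by a rerouting of it, using fresh new nodes, gives a rerouting of $H$.

\paragraph{Decompositions.}
Let $H$ be a network with a set of terminals that meets every component. A {\em decomposition} of $H$ is a rooted binary tree in which each vertex $\nu$ has a subnetwork $H_\nu$ and a {\em region} $R_\nu\sse V_0$, such that:
\begin{enumerate}[(i)]
\item the root has the network $H$, and the tokens of each $H_\nu$ have positions in $R_\nu$;
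\item if $\nu$ has children $\nu_1,\nu_2$, then $H_\nu=H_{\nu_1}\cup H_{\nu_2}$, these two networks share no edge or token, and $R_{\nu_1},R_{\nu_2}$ are disjoint subsets of $R_\nu$;
\item each leaf has at most one token.
\end{enumerate}
Without (iii) we speak of a {\em partial} decomposition. The {\em boundary} of $H_\nu$ consists of its nodes that are terminals or that occur in a leaf outside the subtree of $\nu$. It meets every component of $H_\nu$. The {\em width} is the largest size of a boundary. An {\em $\R$-decomposition} is one whose regions all lie in the family $\R$. The next lemma is a routine dynamic program, given in Appendix~\ref{append-dp}.

\begin{lemma}\label{dp}
Fix $m$ and $w$. Given $\R$, we can compute a list of feasible networks with the following guarantees for every feasible $H^*$ that has an $\R$-decomposition of width at most $w$.
\begin{enumerate}[(a)]
\item If the rewards are integers, some listed $H$ has $\pi(H)\ge\pi(H^*)$ and $c(H)\le c(H^*)$. The time is polynomial in the input size, $|\R|$ and the largest reward.
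\item If we are given $U\ge c(H^*)$, some listed $H$ has $\pi(H)\ge\pi(H^*)$ and $c(H^j)\le c(H^{*j})$ for all $j$. The time is polynomial in the input size, $|\R|$ and $U$.
\end{enumerate}
\end{lemma}

\paragraph{Random partitions.}
We use the excluded minor only through the following two known results.

\begin{theorem}[\cite{AGMW10}; see also~\cite{Filtser24}]\label{covers}
There are constants $s,\kappa$, depending only on $h$, with the following property. Given an edge-weighted $K_h$-minor-free graph and $\rho>0$, we can compute in polynomial time a family of vertex sets of diameter at most $\kappa\rho$, such that every vertex lies in at most $s$ sets and every ball of radius $\rho$ is contained in some set.
\end{theorem}

\begin{theorem}[\cite{DeVos04,DHK05}]\label{fragile}
There is a constant $c_h$ such that, for every $p\ge2$, the vertices of a $K_h$-minor-free graph can be partitioned in polynomial time into $p$ classes so that deleting any one class leaves treewidth at most $c_hp$.
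\end{theorem}

A partition {\em cuts} a set if the set meets at least two of its parts. It is known that covers as in Theorem~\ref{covers} yield random partitions that rarely cut small balls~\cite{CF25}. We prove the form that we need in Appendix~\ref{append-part}.

\begin{lemma}\label{partition}
There is a constant $\beta\ge32$, depending only on $h$, such that for every power of two $\dt\ge\beta$ we can sample in polynomial time a partition of $V$ into {\em cells} with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item Every cell has diameter at most $\dt/4$.
\item Every ball of radius $\dt/\beta$ meets at most $\beta$ cells.
\item For every $\rho\ge0$, each ball of radius $\rho$ is cut with probability at most $\beta\rho/\dt$.
\item Vertices at distance less than $\dt/(8n)$ lie in the same cell.
\end{enumerate}
\end{lemma}

\section{An algorithm with error proportional to the excess}\label{algo}
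Fix $m$ and $\e\in(0,1]$. We choose powers of two $J,\Delta,p,q_0,\eta$, in this order, so that
\begin{gather}
J\ge4\beta,\quad \Delta\ge8J,\qquad
\max\Bigl\{\frac{64\beta^2}{\sqrt J},\ \frac{32\beta^2J\log(128J)}{\log\Delta},\ \frac{16\beta^4\Delta^2}{p}\Bigr\}\le\frac{\e}{72m},\label{const1}\\
q_0\ge\max\{16m\beta\Delta^2,\,100J+1\},\qquad \eta\le 1/J,\qquad 16m\beta q\eta\le1,\quad\text{where }q=q_0\bigl(1+\log\tfrac1\eta\bigr).\label{const2}
\end{gather}
Set $\gamma=\eta/(8\Delta^2)$, $b=c_hp+1$ and $w=m\bigl(2q+2+(100J+1)b\bigr)$.

\paragraph{The graph $G$.}
Multiply all lengths by $2/\gamma$, which does not affect our claims. Subdivide each edge at its midpoint. Subdivide each half further at the distances $x_1,x_2,\dots$ from its original end, where $x_0=0$ and $x_{i+1}=x_i+\max\{1,\lfloor\gamma x_i\rfloor\}$. The resulting graph $G$ has polynomial size. Distinct vertices of $V_0$ are at distance at least $1/\gamma$, and every edge $uv$ has length at most $\max\{1,\gamma\,d(u,V_0)\}$.

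\paragraph{Samples.}
Let $\dt_0$ be the least power of two that is at least $\diam(V)$ and at least $1/\gamma$. The {\em scales} are the powers of two in $[1/\gamma,\dt_0]$; let $L$ be their number. A {\em sample at scale $\dt$} is drawn as follows.
\begin{enumerate}[1.]
\item Pick $\dt'$ uniformly among the $\log\Delta$ powers of two in $[\dt/\Delta^2,\dt/\Delta)$. Note that $\dt'\ge8/\eta\ge\beta$.
\item Draw two independent partitions from Lemma~\ref{partition} with parameter $\dt'$. From now on, {\em cell} refers to the first one. A {\em piece} is a connected component of the subgraph induced by a part of the second one. Fix a vertex $z_A$ in each cell $A$, and a vertex $z_C$ in each piece $C$.
\item Contract the pieces to get a minor $Q$ of $G$. Apply Theorem~\ref{fragile} to $Q$, and {\em delete} a uniformly random one of the $p$ classes. Compute a rooted binary tree decomposition of the remaining graph, with bags of size at most $b$~\cite{Bodlaender96}.
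\item {\em Hang} each cell $A$ at a tree vertex whose bag contains the piece of $z_A$, or at the root if that piece is deleted. Order the cells hung at each tree vertex arbitrarily.
\end{enumerate}
A {\em block} of the sample is either a single cell, or, for some tree vertex $x$, the union of all cells hung strictly below $x$ and a (possibly empty) initial segment of the cells hung at $x$.

\paragraph{The regions.}
Let $M=\lceil\log(8n\Delta^2)\rceil$ and $N=4M+2\lceil\log(2nL)\rceil$. At every scale, draw $N$ independent samples, indexed by $1,\dots,N$. A {\em window} is a set of at most $M$ consecutive scales. A {\em core} is a set $V_0\cap A_1\cap\dots\cap A_r$, with $r\ge0$, where the $A_i$ are cells of samples at distinct scales of one window, and the indices of these samples sum to at most $N$. A nonempty core is determined by a window, a vector of indices and one of its vertices. So there are at most $L\cdot2^{M+N}\cdot n$ of them, which is polynomial.

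Let $\R$ consist of the empty set, the cores, and all intersections of a core with a block of a sample. The algorithm computes $\R$ and runs Lemma~\ref{dp} with width $w$.

\paragraph{Analysis.}
A {\em solution} consists of $s_j$-$t_j$ walks $P_j$ in $G_0$ and disjoint sets $S_j\sse V(P_j)$, for $j\in[m]$. Its reward is $\sum_j\sum_{v\in S_j}\pi_j(v)$. Our main result is the following.

\begin{theorem}\label{mainthm}
Fix $h$, $m$ and $\e>0$. There is a randomized algorithm that outputs a list of solutions such that the following holds for any fixed solution $(P^*_j,S^*_j)_{j\in[m]}$. With probability at least $\frac12$, the list contains a solution of at least the same reward that satisfies
\begin{enumerate}[(a)]
\item $\sum_jc(P_j)\le\sum_j\bigl(c(P^*_j)+\e\cdot\ex(P^*_j)\bigr)$, if the rewards are polynomially bounded integers;
\item $c(P_j)\le c(P^*_j)+\e\cdot\ex(P^*_j)$ for every $j$, if we are given a polynomial upper bound on $\sum_jc(P^*_j)$.
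\end{enumerate}
In both cases the running time is polynomial. The same holds if walks are replaced by trees containing $s_j$ and $t_j$, with excess $c(P_j)-d(s_j,t_j)$.
\end{theorem}

This is immediate from Lemma~\ref{dp} and the next theorem, applied with $\e/2$ in place of $\e$.

\begin{theorem}\label{structure}
Let $H$ be any fixed feasible network. With probability at least $\frac12$, it has a rerouting $\widehat H$ that has an $\R$-decomposition of width at most $w$ and satisfies $c(\widehat H^j)\le c(H^j)+2\e\bigl(c(H^j)-d(s_j,t_j)\bigr)$ for all $j$.
\end{theorem}

We construct $\widehat H$ from the top scale down. The construction is used only in the analysis, and all arbitrary choices in it follow fixed rules. We first define a potential (Lemma~\ref{exfacts}) and one step of the construction. Lemma~\ref{step} shows that a good sample splits a subproblem into smaller ones with bounded width, and Lemma~\ref{good} shows that samples are often good. Lemma~\ref{induction} then bounds the total length. The proof of Lemma~\ref{good} is deferred to Section~\ref{goodproof}.

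\paragraph{The potential.}
Let $\Gm$ be a network of one color. The diameter of a set of edges is that of the positions of their ends. A {\em $\tau$-cover} of $\Gm$ is a partition of its edges into {\em groups}, each of which is a single edge or has diameter at most $\tau$. Let $\Ld_\tau(\Gm)$ be the least total diameter of the groups of a $\tau$-cover, and define
\[
\ex_\tau(\Gm)=c(\Gm)-\Ld_\tau(\Gm),\qquad \Phi_\dt(\Gm)=\sum_{i\ge0}2^{-i}\,\ex_{\dt/\Delta^i}(\Gm).
\]
Both quantities are nonnegative and nondecreasing in their subscript, and $\Phi_\dt\le2\,\ex_\dt$.

\begin{lemma}\label{exfacts}
\begin{enumerate}[(a)]
\item Suppose that $\Gm$ connects $u$ to $v$, and $\rho\le d(u,v)$. In every cover, the groups that touch $\ball(u,\rho)$ have total diameter at least $\rho$. In particular, $\ex_\tau(\Gm)\le c(\Gm)-d(u,v)$.
\item Suppose that the edges of $\Gm$, and further edges of total length at most $a$, are partitioned among networks $\Gm_1,\dots,\Gm_r$. Then $\sum_i\Phi_\dt(\Gm_i)\le\Phi_\dt(\Gm)+2a$.
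\item If $\Gm$ has diameter at most $\dt$ and $\Ld_\tau>2\dt$, then $\Ld_\tau\le2(\ex_\dt-\ex_\tau)$.
\item Let $D=\Phi_\dt-\Phi_{\dt/\Delta}$. If $l\ge1$ is an integer and $\tau\ge\dt/\Delta^l$, then $\ex_\dt-\ex_\tau\le2^{l-1}D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $d(u,\cdot)$ maps each group into an interval of length at most its diameter. Every point of $(0,\rho)$ lies between the values at the two ends of some edge of a $u$-$v$ path, and such an edge touches $\ball(u,\rho)$.

(b) Restricting optimal covers of the $\Gm_i$ to the edges of $\Gm$ shows that $\Ld_\tau(\Gm)\le\sum_i\Ld_\tau(\Gm_i)$. So $\sum_i\ex_\tau(\Gm_i)\le\ex_\tau(\Gm)+a$ for every $\tau$, and the coefficients in $\Phi_\dt$ sum to $2$.

(c) Using a single group gives $\Ld_\dt\le\dt$. Hence $\ex_\dt-\ex_\tau=\Ld_\tau-\Ld_\dt\ge\Ld_\tau/2$.

(d) We have $D=\sum_{i\ge0}2^{-i}(\ex_{\dt/\Delta^i}-\ex_{\dt/\Delta^{i+1}})$, and all terms are nonnegative. Keep those with $i<l$.
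\end{proof}

\paragraph{Tasks.}
For a power of two $\dt$, a {\em task of scale $\dt$} is a triple $(\Gm,X,R)$, consisting of a network, a set of its nodes called terminals, and a region, such that the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item The positions of $\Gm$ have diameter at most $\dt$, and each edge joins positions that are equal or adjacent in $G$. Every component contains a terminal, and all tokens lie in $R$.
\item Each terminal $u$ has a {\em birth scale} $\lambda(u)\ge\dt$, which is a power of two. At most $q_0$ terminals of one color have the same birth scale.
\item If $u,v$ are terminals of the same color and $\lambda(u)<\lambda(v)$, then $d(u,v)>\eta\lambda(u)$.
\end{enumerate}
By (T1) and (T3), all birth scales of one color, except the largest, lie in $[\dt,\dt/\eta)$. So {\em a task has at most $q$ terminals of each color}.

A task is {\em trivial} if it has at most one token. In a nontrivial task we have $\dt\ge1/\gamma$, and all nodes are within distance $\dt$ of $V_0$. So all its edges have length at most $\gamma\dt$.

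\paragraph{Splitting a task.}
Take a nontrivial task $(\Gm,X,R)$ and a sample, both of scale $\dt$. Put $\sigma=\dt'/J$. Then
\begin{equation}\label{short}
1\le\gamma\dt\le\eta\dt'/8\le\sigma/8 .
\end{equation}
We perform the following four steps for each color $j$ separately, writing $\Ld_\tau$ for $\Ld_\tau(\Gm^j)$. To {\em link} two nodes means to join them by a path of new nodes that follows a shortest path of $G$, or by one edge of length zero if their positions agree. No node, link or edge is created twice.

\begin{enumerate}[label=\textbf{Step \arabic*.},wide,labelindent=0pt,itemsep=0.8ex]
\item {\em Cutting.} Each node belongs to the cell that contains its position. For each edge $e=uv$ whose ends belong to different cells, create a node $v_e$ at the position of $v$, let it belong to the cell of $u$, and replace $e$ by $uv_e$. The pair $\{v_e,v\}$ is a {\em gap}. Let $Y$ be the set of positions of gaps.

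\item {\em Merging nearby gaps.} Let $\tau^*$ be the least $\tau\in\{\frac12,1,2,4,\dots\}$ with $\Ld_\tau\le2\dt$. The color is {\em light} if $\tau^*\le\sigma$, and {\em heavy} otherwise. Let $\theta=\min\{\tau^*,\sigma\}$.

Set $Y_{1/2}=Y$. For $\tau=1,2,4,\dots,\theta$, let $Y_\tau$ be a maximal subset of $Y_{\tau/2}$ with pairwise distances greater than $\tau$, and give each point of $Y_{\tau/2}$ a parent in $Y_\tau$ within distance $\tau$. Thus each $y\in Y$ has ancestors $y=y_{1/2},y_1,\dots,y_\theta$, with $d(y,y_\tau)\le2\tau$.

For each gap node $u$, with position $y$ and belonging to cell $A$, create nodes $\nd{A,y_\tau,\tau}$ at the positions $y_\tau$. Link $u$ to the first of them, and link each to the next. These links belong to $A$. If $\nd{A,y,\tau}$ exists, then
\begin{equation}\label{close}
d(y,A)\le2\tau+\gamma\dt\le3\sigma\le\dt'/\beta,\qquad\text{and hence}\quad d(y,z_A)\le\dt'/2 .
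\end{equation}
By (P2), for each $y$ and $\tau$ this happens for at most $\beta$ cells. We abbreviate $\nd{A,y,\theta}$ to $\nd{A,y}$, and say that $A$ {\em uses} $y$ if this node exists.

\item {\em Reconnecting.} For a light color, all points of $Y_\theta$ are {\em regular}. For a heavy color, a point of $Y_\theta$ is {\em near} if it is within distance $\sigma$ of a terminal of this color. Let $Y'$ be the set of the other points of $Y_\theta$. For $y\in Y'$, let $W(y)$ be the union of shortest paths in $G$ from $y$ to $z_A$, over the cells $A$ that use $y$. We call $y\in Y'$ {\em crowded} if $|Y'\cap\ball(y,2\dt')|>100J$, {\em broken} if $W(y)$ meets a deleted piece, and {\em regular} if it is neither. We connect the nodes $\nd{A,y}$ of each point $y\in Y_\theta$ as follows.
\begin{enumerate}[(a),leftmargin=2.5em]
\item If $y$ is regular, identify them into a single node $\nd{y}$.
\item If $y$ is near, link them all to one terminal of this color within distance $\sigma$ of $y$. The link from $\nd{A,y}$ belongs to $A$.
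\item If $y$ is crowded or broken, link each $\nd{A,y}$ to a node $\nd{A}$ at $z_A$. This link belongs to $A$. Among all nodes that are linked to $\nd{A}$ in this way, choose one as the {\em gate} $g_A$. Then add {\em outer edges}, which belong to no cell:
\begin{itemize}
\item If $y$ is broken, join the gate of each cell that uses $y$ to a {\em hub}. The hub is a single new node for this color, placed at any position of $\Gm$.
\item Otherwise, create a node $\nd{C}$ at $z_C$ for each piece $C$ met by $W(y)$. Join $\nd{C}$ to $\nd{C'}$ whenever an edge of $W(y)$ joins two distinct pieces $C,C'$. For each cell $A$ that uses $y$, join $g_A$ to $\nd{C}$, where $C$ is the piece of $z_A$.
\end{itemize}
\end{enumerate}

\item {\em Correcting parities.} Let $Z_j$ be the graph formed by all links and outer edges. It connects the two nodes of every gap. Choose such a path for each gap, and double every edge of $Z_j$ that lies on an even number of the chosen paths.
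\end{enumerate}

Let $\widetilde\Gm$ be the resulting network, and let $a_j=c(\widetilde\Gm^j)-c(\Gm^j)\le2c(Z_j)$. After Step~4, the degree of a node in the added graph has the parity of the number of gaps that contain it. This makes each $v_e$ even, and restores the parity of each original node. So $\widetilde\Gm$ is a rerouting of $\Gm$.

For a cell $A$, let $\Gm_A$ consist of the nodes that belong to $A$ after Step~1, with their tokens and the edges among them, together with the links of $A$ (including their ends and doubled edges). Let $X_A$ consist of the nodes of $X$ in $\Gm_A$, which keep their birth scales, and of the {\em new terminals}, namely the nodes $\nd{y}$ and the gates in $\Gm_A$. The new terminals get birth scale $\dt'$.

Write $D_j=\Phi_\dt(\Gm^j)-\Phi_{\dt/\Delta}(\Gm^j)$. The sample is {\em good} for the task if:
\begin{enumerate}[label=(G\arabic*)]
\item $|Y_\theta|\le q_0$ for every light color;
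\item for every $u\in X$, the set $\ball(u,2\eta\dt')$ lies in a single cell;
\item $a_j\le\e D_j/3$ for every color $j$.
\end{enumerate}

\begin{lemma}\label{good}
A random sample at scale $\dt$ is good for any given nontrivial task of scale $\dt$ with probability at least $\frac12$.
\end{lemma}

\begin{lemma}\label{step}
Suppose that the sample is good.
\begin{enumerate}[(a)]
\item Each $(\Gm_A,X_A,R\cap A)$ is a task of scale $\dt'$.
\item $\widetilde\Gm$, with terminals $X$, has a partial decomposition of width at most $w$ and root region $R$, in which every region is empty or is the intersection of $R$ with a block. Its leaves are networks without tokens, and the networks $\Gm_A$, with region $R\cap A$ and boundary contained in $X_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The nodes placed in $\Gm_A$ by Steps 1, 2 and 3(b) are within distance $\dt'/4+4\sigma\le\dt'/2$ of $z_A$. By \eqref{close}, the links of Step 3(c) also stay within distance $\dt'/2$ of $z_A$. So $\Gm_A$ has diameter at most $\dt'$. A component left after Step~1 contains a node of $X$ or a gap node, and every gap node is connected within $\Gm_A$ to $X_A$. This gives (T1).

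A light color has at most $q_0$ new terminals by (G1). For a heavy color, the regular points used by $A$ are within distance $\dt'$ of each other and are not crowded. So there are at most $100J$ of them, and there is at most one gate. The old terminals have birth scale at least $\dt>\dt'$, so (T2) follows.

For (T3), we show that each new terminal is at distance more than $\eta\dt'$ from every $u\in X$ of its color. For a heavy color its position lies in $Y'$, and $\sigma\ge\eta\dt'$. For a light color its position is an end of a cut edge. If it were within distance $\eta\dt'$ of $u$, then by \eqref{short} both ends of that edge would lie in $\ball(u,2\eta\dt')$, contradicting (G2).

(b) Treat an outer edge and its copy, if any, as one leaf with empty region. For each cell $A$, start from $\Gm_A$ and add the at most $2m$ outer edges at its gates one at a time. Call the result $\Gm^+_A$, and hang it where $A$ hangs. Hang each edge $\nd{C}\nd{C'}$ at a tree vertex whose bag contains $C$ and $C'$; one exists, since these pieces are adjacent in $Q$ and are not deleted. We refer to these edges and to the $\Gm^+_A$ as {\em items}.

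Now process the tree decomposition bottom-up. At a tree vertex $x$, unite the networks obtained at its children (at a leaf, start with the empty network). Then add the $\Gm^+_A$ hung at $x$ in order, and then the edges hung at $x$ one at a time. The region of each network so obtained is the intersection of $R$ with the union of the cells added so far, which is a block.

The only nodes that $\Gm_A$ shares with other leaves lie in $X_A$. So the networks formed while building $\Gm^+_A$ have boundary size at most $m(q+2)\le w$. Next consider a network formed at $x$. Its items hang in the subtree of $x$, and all other items hang at $x$ or outside this subtree. Fix a color. Its boundary nodes are of the following kinds.
\begin{itemize}
\item Nodes of $X$, the hub, and, if the color is light, nodes $\nd{y}$. There are at most $q+1+q_0$ of these.
\item Nodes $\nd{C}$. Every item that contains $\nd{C}$ hangs at a bag containing $C$. So if $\nd{C}$ is in the boundary, then $C$ lies in the bag of $x$. There are at most $b$ of these.
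\item Nodes $\nd{y}$ of a heavy color, where $y$ is used by a cell $A$ that has been added and by a cell $A'$ that has not. As $y$ is not broken, the pieces met by $W(y)$ are undeleted and form a connected subgraph of $Q$, which includes the pieces of $z_A$ and $z_{A'}$. The bags that meet this subgraph form a subtree, and this subtree must contain $x$. So $W(y)$ meets a piece $C$ in the bag of $x$, whence $d(y,z_C)\le3\dt'/4$. Two such points with the same $C$ are within distance $2\dt'$, and they are not crowded. So there are at most $100Jb$ of these nodes.
\end{itemize}
The total over all colors is at most $w$.
\end{proof}

For the analysis, extend the samples at each scale to an infinite independent sequence. We {\em process} a nontrivial task by splitting it with the first sample of its scale that is good for it, and then processing the tasks $(\Gm_A,X_A,R\cap A)$. Such a sample exists almost surely, by Lemma~\ref{good}. Trivial tasks are left alone. The recursion ends, because tasks of scale less than $1/\gamma$ are trivial.

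\begin{lemma}\label{induction}
Processing a task $(\Gm,X,R)$ of scale $\dt$ yields a rerouting $\widehat\Gm$ with $c(\widehat\Gm^j)\le c(\Gm^j)+\e\Phi_\dt(\Gm^j)$ for all $j$, and a decomposition of $\widehat\Gm$ of width at most $w$ with root region $R$. Every region in it is empty, equal to $R$, or the intersection of the region of a nontrivial task with a block of the sample used for that task.
\end{lemma}

\begin{proof}
We use induction on $\dt$. A trivial task is a single leaf, with at most $mq$ boundary nodes. Otherwise, take the partial decomposition of Lemma~\ref{step}(b), and replace each leaf $\Gm_A$ by $\widehat\Gm_A$ and its decomposition. This gives a rerouting $\widehat\Gm$ of $\Gm$. No boundary grows, since the boundary of $\Gm_A$ lies in $X_A$ and the new nodes of $\widehat\Gm_A$ occur nowhere else. By the induction hypothesis, Lemma~\ref{exfacts}(b), and the fact that $\dt'\le\dt/\Delta$,
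\[
c(\widehat\Gm^j)-c(\Gm^j)\le a_j+\e\sum_A\Phi_{\dt'}(\Gm^j_A)\le a_j+\e\bigl(\Phi_{\dt/\Delta}(\Gm^j)+2a_j\bigr)\le3a_j+\e\bigl(\Phi_\dt(\Gm^j)-D_j\bigr).
\]
By (G3), this is at most $\e\Phi_\dt(\Gm^j)$.
\end{proof}

\begin{proofof}{Theorem~\ref{structure}}
Subdivide the edges of $H$ along shortest paths. With its terminals, all given birth scale $\dt_0$, and the region $V_0$, it is then a task of scale $\dt_0$. Lemmas~\ref{induction} and~\ref{exfacts}(a) give the bounds on width and length. It remains to show that, with probability at least $\frac12$, every nontrivial task uses one of the first $N$ samples of its scale and has a core as its region. All regions then lie in $\R$.

For a token $v$ and a scale $\dt$, at most one nontrivial task of scale $\dt$ holds $v$. Let $I(v,\dt)$ be the index of the sample that it uses, or $0$ if there is no such task. The task is determined by the samples at larger scales. Conditioned on those, Lemma~\ref{good} gives $\Pr[I(v,\dt)>i]\le2^{-i}$, so the conditional expectation of $2^{I(v,\dt)/2}$ is at most $\sum_{i\ge1}2^{-i/2}<4$. Hence, for each window,
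\[
\Pr\Bigl[\sum_{\dt\text{ in the window}}I(v,\dt)>N\Bigr]\le4^M2^{-N/2}\le\frac1{2nL}.
\]
There are at most $n$ tokens and $L$ maximal windows. So with probability at least $\frac12$, all these sums are at most $N$. Assume that this is the case.

Consider a nontrivial task of scale $\dt$ other than the first one. Its region is $V_0\cap A_1\cap\dots\cap A_r$, where $A_i$ is a cell of the sample used by its $i$-th ancestor from the top. The cell $A_r$ has diameter at most $\dt/4$. If the $i$-th ancestor has scale at least $8n\Delta^2\dt$, then its partition has parameter at least $8n\dt$, so $A_r\sse A_i$ by (P4), and $A_i$ can be omitted. The remaining ancestors have distinct scales in $(\dt,8n\Delta^2\dt)$, which lie in one window. They all hold the tokens of our task, so the indices of their samples sum to at most $N$. The region is therefore a core.
\end{proofof}

\subsection{Showing that a random sample is good}\label{goodproof}
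Fix a nontrivial task and a color $j$. We drop the argument $\Gm^j$ from $\Ld_\tau$ and $\ex_\tau$, and write $D=D_j$. We first show that crowded points force $\Ld$ to drop near the scale $\dt'$.

\begin{lemma}\label{crowded}
The number of crowded points is at most $8(\ex_{16\dt'}-\ex_{\sigma/8})/\sigma$.
\end{lemma}

\begin{proof}
Only heavy colors have crowded points, so $\theta=\sigma$. Take an optimal $(\sigma/8)$-cover of $\Gm^j$. By \eqref{short}, all its groups have diameter at most $\sigma/8$. Each $y\in Y'$ is the position of a node of $\Gm^j$ that is connected to a terminal at distance more than $\sigma$. By Lemma~\ref{exfacts}(a), the groups that touch $\ball(y,\sigma/4)$ have total diameter at least $\sigma/4$. The points of $Y'$ are more than $\sigma$ apart, so no group touches two of these balls.

Let $Y''$ be a maximal set of crowded points with pairwise distances greater than $4\dt'$. Let $r$ be the number of points of $Y'$ within distance $4\dt'$ of $Y''$. By maximality, $r$ is at least the number of crowded points. Also $r\ge100J|Y''|$, since the balls of radius $2\dt'$ around the points of $Y''$ are disjoint.

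Assign each of these $r$ points $y$, together with the groups that touch $\ball(y,\sigma/4)$, to a nearest point of $Y''$. Merge all groups assigned to the same point. Each merged group has diameter at most $2(4\dt'+3\sigma/8)\le9\dt'$, so
\[
\Ld_{16\dt'}\le\Ld_{\sigma/8}-r\sigma/4+9J\sigma|Y''|\le\Ld_{\sigma/8}-r\sigma/8.\qedhere
\]
\end{proof}

\begin{proofof}{Lemma~\ref{good}}
Condition on $\dt'$. This determines $\sigma$, $\theta$, and whether the color is light. For $\tau\le\theta$, fix an optimal $\tau$-cover. Each point of $Y_\tau$ is the position of the gap of some cut edge. The edges of two different points cannot lie in the same group, since the points are more than $\tau$ apart. By (P3), a group of diameter $\rho$ contains a cut edge with probability at most $\beta\rho/\dt'$. Hence
\begin{equation}\label{count}
\E\bigl[\,|Y_\tau|\ \big|\ \dt'\,\bigr]\le\beta\Ld_\tau/\dt'.
\end{equation}
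For a light color, \eqref{count} with $\tau=\theta=\tau^*$ is at most $2\beta\Delta^2$. By Markov's inequality and \eqref{const2}, (G1) fails with probability at most $2m\beta\Delta^2/q_0\le\frac18$. By (P3), (G2) fails with probability at most $mq\cdot2\beta\eta\le\frac18$. For (G3), we split $c(Z_j)$ into three parts.

\smallskip\noindent{\em Links of Steps 2 and 3(b).}
For each $\tau<\theta$, there are at most $\beta|Y_\tau|$ links from level $\tau$ to level $2\tau$, each of length at most $2\tau$. A heavy color also has at most $\beta|Y_\sigma|$ links in Step 3(b), each of length at most $\sigma$. So these links have total length at most $\sum_\tau2\beta\tau|Y_\tau|$, where $\tau$ ranges over the levels with $\tau\le\sigma$ and $\tau<\tau^*$. Each such $\tau$ has $\Ld_\tau>2\dt$. Write $\tau=\dt'/2^i$, where $i\ge\log J$. Since $\Delta\ge4$, we have $\tau\ge\dt/\Delta^{2+\lceil i/2\rceil}$. So Lemma~\ref{exfacts}(c) and (d) give $\Ld_\tau\le8\cdot2^{i/2}D$. By \eqref{count}, the expected length is at most
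\[
\sum_{i\ge\log J}2\beta^2\,2^{-i}\cdot8\cdot2^{i/2}D\le\frac{64\beta^2}{\sqrt J}\,D .
\]

\smallskip\noindent{\em Crowded points that are not broken.}
Condition also on the cells. This determines $Y'$, the crowded points, and the graphs $W(y)$, each of which has length at most $\beta\dt'/2$. The second partition is independent of these. So by (P3), the expected number of edges of $W(y)$ that join distinct pieces is at most $\beta^2/2$.

Such a point $y$ causes at most $\beta$ links of length at most $\dt'/2$, and at most $\beta$ edges $g_A\nd{C}$. These edges and the edges $\nd{C}\nd{C'}$ have length at most $\dt'$. So the expected cost of $y$ is at most $(\frac32\beta+\frac12\beta^2)\dt'\le\beta^2\dt'$. By Lemma~\ref{crowded}, the total is at most $8\beta^2J(\ex_{16\dt'}-\ex_{\sigma/8})$.

We now average over $\dt'$. The last difference is the sum of the increments $\ex_\tau-\ex_{\tau/2}$ over the powers of two $\tau\in(\dt'/(8J),16\dt']$. All these $\tau$ lie in $(\dt/\Delta^3,\dt]$, and each occurs for at most $\log(128J)$ of the $\log\Delta$ values of $\dt'$. By Lemma~\ref{exfacts}(d), $\ex_\dt-\ex_{\dt/\Delta^3}\le4D$. So the expected cost of this part is at most
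\[
\frac{32\beta^2J\log(128J)}{\log\Delta}\,D .
\]

\smallskip\noindent{\em Broken points.}
Given $\dt'$ and the cells, $W(y)$ meets at most $1+\beta^2/2\le\beta^2$ pieces in expectation. Each piece is deleted with probability $1/p$, so $y$ is broken with probability at most $\beta^2/p$. It then causes at most $\beta$ links and $\beta$ edges to the hub, each of length at most $\dt$. The color is heavy and $\sigma\ge\dt/\Delta^3$, so $\Ld_\sigma\le8D$ by Lemma~\ref{exfacts}(c) and (d). By \eqref{count}, the expected cost is at most
\[
2\beta\dt\cdot\frac{\beta^2}{p}\cdot\frac{8\beta D}{\dt'}\le\frac{16\beta^4\Delta^2}{p}\,D .
\]

By \eqref{const1}, each of the three parts is at most $\e D/(72m)$. So $\E[a_j]\le\e D_j/(12m)$. By Markov's inequality and a union bound over the colors, (G3) fails with probability at most $\frac14$. The three failure probabilities sum to at most $\frac12$.
\end{proofof}

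\section{Applications}\label{apps}
Throughout this section, $h$ and a rational $\e\in(0,1)$ are fixed, and $n_0=|V_0|$. Our algorithms always return feasible solutions. They achieve the stated guarantees with probability at least $\frac12$, which can be amplified by repetition.

\subsection{Orienteering}
In {\em point-to-point orienteering} we are given rewards $\pi:V_0\to\mathbb{Q}_{\ge0}$, vertices $s,t$, and a budget $B\ge d(s,t)$. We seek an $s$-$t$ walk of length at most $B$ whose vertex set has maximum reward. {\em Cycle orienteering} is the case $s=t$, and {\em rooted orienteering}, where $t$ is free, is solved by trying every $t$.

\begin{theorem}\label{orientthm}
Rooted, point-to-point and cycle orienteering have a randomized PTAS in $K_h$-minor-free graphs.
\end{theorem}

\begin{proof}
Set the reward of each $v$ with $d(s,v)+d(v,t)>B$ to zero. The largest remaining reward $\pi_{\max}$ is at most the optimum, and we may assume that it is positive. Round the rewards down to multiples of $\e\pi_{\max}/n_0$. This loses at most an $\e$-fraction of the optimum, and after scaling the rewards are polynomially bounded integers.

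Let $P^*$ be an optimal walk for these rewards, let $\Pi$ be its reward, and let $m=\lceil1/\e\rceil$. Credit the reward of each vertex to its first occurrence on $P^*$. Let $u_0$ and $u_m$ be the two ends of $P^*$. For $0<i<m$, let $u_i$ be the first occurrence at which the accumulated reward reaches $i\Pi/m$. These occurrences split $P^*$ into $m$ subwalks, and the interior of each is credited with at most $\Pi/m$.

Let $e$ be the largest excess of a subwalk, and replace one subwalk that attains it by a shortest path. The $m$ walks now have total length at most $B-e$ and total excess at most $me$, and they visit vertices of total reward at least $(1-1/m)\Pi$. Assign each of these vertices to one walk that visits it.

For every choice of $u_1,\dots,u_{m-1}$, run Theorem~\ref{mainthm}(a) with accuracy $1/m$, pairs $(u_{j-1},u_j)$, and $\pi_j=\pi$. Concatenate the walks of each listed solution, and return the best walk of length at most $B$ (or a shortest path if there is none). For the right choice, with probability at least $\frac12$, some listed solution has reward at least $(1-\e)\Pi$ and length at most $B-e+\frac1m\cdot me=B$. We thus collect at least $(1-\e)^2$ times the optimum.
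\end{proof}

\subsection{Quota problems}
Given a set of clients and a number $\ell$, the {\em $\ell$-stroll} problem asks for a shortest $s$-$t$ walk that visits at least $\ell$ clients. The {\em minimum-excess path} problem has the same feasible solutions, but its objective is the excess. The {\em $\ell$-MST} problem asks for a shortest tree that contains a root $s$ and at least $\ell$ clients.

\begin{theorem}\label{quotathm}
The minimum-excess path, $\ell$-stroll and $\ell$-MST problems have a randomized PTAS in $K_h$-minor-free graphs.
\end{theorem}

\begin{proof}
Give each client reward $1$, and apply Theorem~\ref{mainthm}(a) with $m=1$. For $\ell$-MST, use the tree version with $t=s$. Return the shortest listed solution of reward at least $\ell$ (or any feasible solution if there is none). With probability at least $\frac12$ its excess, and hence also its length, is at most $1+\e$ times that of an optimal solution.
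\end{proof}

\subsection{The \boldmath$k$ minimum-latency problem (\kmlp)}
We are given depots $r_1,\dots,r_k$, not necessarily distinct, and weights $\omega_v\ge0$. We seek walks from the depots that together visit every vertex. The objective is $\sum_v\omega_vt_v$, where $t_v$ is the first time at which some walk reaches $v$. The reduction below adapts that of Sitters~\cite{Sitters21} to weights and several vehicles.

\begin{theorem}\label{mlpthm}
For every fixed $k$, weighted multi-depot \kmlp{} has a randomized PTAS in $K_h$-minor-free graphs.
\end{theorem}

\begin{proof}
Depots have latency $0$, so we may give them weight $0$. Fix an optimal solution, with latencies $t^*_v$, in which each walk is a concatenation of at most $n_0$ shortest paths. Each walk then has at most $n_0^2$ edges, and all latencies are at most $T=n_0\cdot\diam(V_0)$. For integers $a\ge0$, let $T_a=(1+\e)^a$, and let $\Omega^*_a$ be the weight that the optimum visits by time $T_a$. Let $\Omega$ be the total weight.

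Let $K=\lceil\e^{-2}\rceil$. For a shift $u\in\{0,\dots,K-1\}$, split the indices $a$ into {\em phases} according to the value of $\lfloor(a+u)/K\rfloor$. We try every shift and keep the best result. In phase $I$, the vehicles leave their depots at time
\[
S_I=2(1+3\e)\sum_{I'\text{ before }I}T_{\max I'},
\]
follow walks of length at most $(1+3\e)T_{\max I}$, and return. Waiting can be removed at the end. For $a\in I$, let $F_a=S_I+(1+3\e)T_a$, and let $\alpha_a=F_{a+1}-F_a>0$. Let $\Omega_a$ be the weight that the walks of phase $I$ visit within their first $(1+3\e)T_a$ units of length. We find walks such that
\begin{equation}\label{phase}
\sum_{a\in I}\alpha_a\Omega_a\ge\sum_{a\in I}\alpha_a\Omega^*_a .
\end{equation}
We stop with the first phase that has $T_{\min I}\ge T$. In it, one vehicle visits every vertex within length $T$, so \eqref{phase} holds. The number of phases is polynomial.

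For any earlier phase $I$, round the edge lengths up to multiples of $\mu=\e T_{\min I}/n_0^2$. For $a\in I$, the part of an optimal walk traversed by time $T_a$ then has rounded length at most $(1+\e)T_a$, which is polynomial in units of $\mu$. Cut the walk of each vehicle $i$ at the last vertex that it reaches by time $T_a$, for every $a\in I$. This gives $m=k|I|$ subwalks, indexed by the pairs $(i,a)$. Assign each $v$ with $t^*_v\le T_{\max I}$ to the subwalk $(i,a)$, where vehicle $i$ reaches $v$ first and $a$ is the least index in $I$ with $t^*_v\le T_a$. Under the rewards
\[
\pi_{(i,a)}(v)=\omega_v\sum_{a'\in I,\ a'\ge a}\alpha_{a'},
\]
the total reward of this solution is the right side of \eqref{phase}.

Run Theorem~\ref{mainthm}(b) for every choice of the end-points of the subwalks. Among the listed solutions in which, for all $i$ and $a$, the subwalks of vehicle $i$ up to index $a$ have total length at most $(1+3\e)T_a$, take one of maximum reward (if there is none, the vehicles stay at their depots). The left side of \eqref{phase} is at least this reward. Since $(1+\e)^2\le1+3\e$, we obtain \eqref{phase} with probability at least $\frac12$. Logarithmically many repetitions ensure that all phases succeed together with probability at least $\frac12$.

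By time $F_a$ we have visited weight at least $\Omega_a$. Let $a(v)$ be the least $a$ with $t^*_v\le T_a$. By \eqref{phase}, our total latency is at most
\[
F_0\,\Omega+\sum_a\alpha_a(\Omega-\Omega_a)\le F_0\,\Omega+\sum_a\alpha_a(\Omega-\Omega^*_a)=\sum_v\omega_vF_{a(v)} .
\]
Each index ends a phase for exactly one of the $K$ shifts, and $\sum_{a'<a}T_{a'}\le T_a/\e$. So the average of $F_a$ over the shifts is at most $(1+3\e)\bigl(1+\frac{2}{\e K}\bigr)T_a\le(1+3\e)(1+2\e)T_a$. Finally, $T_{a(v)}\le(1+\e)t^*_v$ for every $v$ that is not a depot. The best shift therefore gives a $(1+O(\e))$-approximation.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{dp}}\label{append-dp}
A {\em part} is a network with a region from $\R$ that contains its tokens, and with at most $w$ designated boundary nodes that meet every component. In the walk version, all its other nodes must have even degree. Every $H^*_\nu$ in the given decomposition is a part. The {\em type} of a part records its region, the positions and colors of its boundary nodes, which boundary nodes are connected to each other, and, in the walk version, their degree parities. There are polynomially many types.

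Suppose that we glue two parts with disjoint regions by identifying some boundary nodes of equal position and color, and then choose a new region containing both old ones and a new boundary among the old boundary nodes. The types of the two parts determine whether the result is a part, and if so, its type. Hence any $H^*_\nu$ can be exchanged for a part of the same type without affecting feasibility. We use this twice to simplify $H^*$, without changing its reward or increasing the length of any color.

First, we make the leaves small. Consider a component of a leaf, and let $S$ consist of its boundary nodes and of the node with the token, if it has one. Take a minimal subtree $F$ that contains $S$. At most $2|S|$ nodes of $F$ lie in $S$ or have degree other than $2$ in $F$. Keep these nodes, and replace each path of $F$ between consecutive kept nodes by one edge. In the walk version, the edges outside $F$ form a graph whose odd-degree nodes are all kept. This graph contains edge-disjoint paths that pair up those nodes, and we replace each such path by one edge too. Discard everything else. The leaf now has $O(w)$ nodes and edges and the same type.

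Second, suppose that $\nu'$ is a proper descendant of $\nu$ with the same type and the same number of tokens. Then the two have the same tokens, and we replace the subtree at $\nu$ by the subtree at $\nu'$. When this is no longer possible, the height of the decomposition is at most the number of types times $|V_0|+1$.

The dynamic program has one entry for each type and {\em key}. In (a), the key is the reward, and we store the shortest part found so far. In (b), the key is the vector of the $m$ lengths, each at most $U$, and we store the part of largest reward found so far. We initialize the table with all parts that have $O(w)$ nodes and edges and at most one token. In each round, we glue all pairs of entries in all possible ways and update the table. By induction, after $i$ rounds, every $H^*_\nu$ of height at most $i$ is matched or beaten by the entry with its type and key. So polynomially many rounds suffice. We output all entries whose type is that of a feasible network.

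It suffices to store the tokens of a part and, in binary, its number of edges of each color between each pair of positions. At the end, we reduce each positive multiplicity to $1$ or $2$, keeping its parity, and take Euler trails or spanning trees. \qed

\section{Proof of Lemma~\ref{partition}}\label{append-part}
Let $s,\kappa$ be as in Theorem~\ref{covers}, with $\kappa\ge1$ a power of two. Set $\beta=32s\kappa$ and $\rho_0=\dt/(8\kappa)$. Let $d'$ be the shortest-path pseudometric obtained by giving length zero to all edges shorter than $\dt/(8n)$. Then $d'\le d\le d'+\dt/8$. Contract those edges, apply Theorem~\ref{covers} with radius $\rho_0$, and lift the resulting sets back to $V$. They have diameter at most $\dt/4$ under $d$.

For each set $S$, let $f_S(v)=d'(v,V\setminus S)$. This function is integer-valued and $1$-Lipschitz for $d$. (If $S=V$, we simply use the partition $\{V\}$.) Every $v$ has a set $S$ with $f_S(v)>\rho_0$. Choose $t$ uniformly among the $\rho_0/2$ integers in $[\rho_0/2,\rho_0)$. Assign each $v$ to the first set $S$, in a fixed order, with $f_S(v)>t$. The cells are the resulting classes. Property (P1) is clear. Property (P4) holds because such vertices are at $d'$-distance zero.

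Consider $\ball(x,\rho)$ with $\rho\le\rho_0/4$. If $f_S(v)>t$ for some $v$ in this ball, then $f_S(x)>0$, so $S$ is one of the at most $s$ sets that contain $x$. Since $\dt/\beta\le\rho_0/4$, this gives (P2). The ball is cut only if, for one of these sets $S$, it contains vertices $v,v'$ with $f_S(v')\le t<f_S(v)$. For each $S$ this holds for at most $2\rho$ values of $t$. So the probability is at most $4s\rho/\rho_0=\beta\rho/\dt$. For $\rho>\rho_0/4$, we have $\beta\rho/\dt\ge1$, and (P3) is trivial. \qed

\begin{thebibliography}{99}\small
\bibitem{AGMW10} I. Abraham, C. Gavoille, D. Malkhi, and U. Wieder. Strong-diameter decompositions of minor free graphs. {\em Theory Comput. Syst.}, 47(4), 2010.
\bibitem{Arora98} S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. {\em J. ACM}, 45(5), 1998.
\bibitem{BGK16} Y. Bartal, L.-A. Gottlieb, and R. Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. {\em SIAM J. Comput.}, 45(4), 2016.
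\bibitem{BCKLMM07} A. Blum, S. Chawla, D. Karger, T. Lane, A. Meyerson, and M. Minkoff. Approximation algorithms for orienteering and discounted-reward TSP. {\em SIAM J. Comput.}, 37(2), 2007.
\bibitem{Bodlaender96} H. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. {\em SIAM J. Comput.}, 25(6), 1996.
\bibitem{CCCLPP25} H.-C. Chang, V. Cohen-Addad, J. Conroy, H. Le, M. Pilipczuk, and M. Pilipczuk. Embedding planar graphs into graphs of treewidth $O(\log^3n)$. In {\em SODA}, 2025.
\bibitem{CGRT03} K. Chaudhuri, B. Godfrey, S. Rao, and K. Talwar. Paths, trees, and minimum latency tours. In {\em FOCS}, 2003.
\bibitem{CKP12} C. Chekuri, N. Korula, and M. P\'al. Improved algorithms for orienteering and related problems. {\em ACM Trans. Algorithms}, 8(3), 2012.
\bibitem{CH08} K. Chen and S. Har-Peled. The Euclidean orienteering problem revisited. {\em SIAM J. Comput.}, 38(1), 2008.
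\bibitem{CA22} V. Cohen-Addad. Bypassing the surface embedding: approximation schemes for network design in minor-free metrics. In {\em STOC}, 2022.
\bibitem{CLPP23} V. Cohen-Addad, H. Le, M. Pilipczuk, and M. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. In {\em FOCS}, 2023.
\bibitem{CF25} J. Conroy and A. Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. In {\em STOC}, 2025.
\bibitem{DHK05} E. Demaine, M. Hajiaghayi, and K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. In {\em FOCS}, 2005.
\bibitem{DeVos04} M. DeVos, G. Ding, B. Oporowski, D. Sanders, B. Reed, P. Seymour, and D. Vertigan. Excluding any graph as a minor allows a low tree-width 2-coloring. {\em J. Combin. Theory Ser. B}, 91, 2004.
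\bibitem{DFPS22} S. Dezfuli, Z. Friggstad, I. Post, and C. Swamy. Combinatorial algorithms for rooted prize-collecting walks and applications to orienteering and minimum-latency problems. In {\em IPCO}, 2022.
\bibitem{Filtser24} A. Filtser. On sparse covers of minor free graphs, low dimensional metric embeddings, and other applications. arXiv:2401.14060, 2024.
\bibitem{GKR22} L.-A. Gottlieb, R. Krauthgamer, and H. Rika. Faster algorithms for orienteering and $k$-TSP. {\em Theoret. Comput. Sci.}, 914, 2022.
\bibitem{Klein08} P. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. {\em SIAM J. Comput.}, 37(6), 2008.
\bibitem{Le26} H. Le. Planar graphs embed into graphs with treewidth $O(\log n/\e)$. arXiv:2611.31072, 2026.
\bibitem{PS15} I. Post and C. Swamy. Linear programming-based approximation algorithms for multi-vehicle minimum latency problems. In {\em SODA}, 2015.
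\bibitem{RS24} K. Ren and M. Salavatipour. Approximation schemes for orienteering and deadline TSP in doubling metrics. arXiv:2405.00818, 2024.
\bibitem{Sitters21} R. Sitters. Polynomial time approximation schemes for the traveling repairman and other minimum latency problems. {\em SIAM J. Comput.}, 50(5), 2021. Also arXiv:1307.4289.
\end{thebibliography}

\end{document}
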